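\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\Hb{\mathbb H}
\def\Mc{\mathcal M}\def\Rc{\mathcal R}\def\Cc{\mathcal C}\def\Dc{\mathcal D}
\def\Ec{\mathcal E}\def\Gc{\mathcal G}\def\Hc{\mathcal H}\def\Kc{\mathcal K}
\def\Jc{\mathcal J}\def\Pc{\mathcal P}
\def\sP{\mathsf P}\def\sQ{\mathsf Q}\def\sB{\mathsf B}
\def\kk{\mathbf k}\def\Lb{\mathbf L}\def\HH{\mathbf H}\def\1{\mathbf 1}
\def\eps{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\def\err{\mathrm{err}}\def\Ent{\mathrm{Ent}}\def\Tr{\mathrm{Tr}}

\title{Superprocesses with interactive branching: uniqueness in law and
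comparison for the HJB equation in the space of finite measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study controlled superprocesses whose drift, diffusion and branching rate
depend on the position and on the current measure. For Lipschitz coefficients
and a branching rate bounded away from zero, we prove that the martingale
problem is well posed, in every dimension and for interactions of any strength.
When the control acts on the drift of a uniformly elliptic motion, we prove a
comparison principle for the second-order HJB equation. The value function is
then its unique viscosity solution. When all coefficients are controlled and
only continuous, we prove a converse to the classical verification theorem.
Examples show that neither non-degeneracy assumption can be omitted.
\end{abstract}

\noindent\textbf{MSC Classification:} 60J68, 93E20, 49L25, 35R15.

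\noindent\textbf{Keywords:} superprocesses, interactive branching, stochastic
control, viscosity solutions, lookdown construction.

\section{Introduction}

Superprocesses describe large critical branching populations in space. Their
optimal control was introduced by Ocello \cite{O}, who derived a
Hamilton--Jacobi--Bellman (HJB) equation on the space of finite measures. His
verification theorem identifies a smooth solution of this equation, when one
exists, with the value function. He conjectured that the value function can be
characterized as a viscosity solution by means of a comparison theorem.

The distinctive term of the equation is $\gamma\,\delta^2_\lambda v(x,x)$, where
$\gamma$ is the branching rate. Li \cite{Li} proved that the value function is
a viscosity solution if it is continuous, and obtained uniqueness for
$\gamma\equiv0$. The comparison principle of Ekren, He, Lan and Tan \cite{EHLT}
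also concerns equations without this term. Comparison is known for finite
branching populations \cite{O2} and for measure-valued martingales
\cite{CKLS}, where one can reduce to finite dimension.

For $\gamma=\gamma(x,\lambda)$ there is an obstacle even without control,
namely the old problem of uniqueness in law for interactive branching.
Interactive \emph{motions} were treated by Perkins \cite{P95,P02} and by
Donnelly and Kurtz \cite{DK}. Results on interactive branching or resampling
rates cover finite or countable state spaces \cite{ABBP,BP}, small perturbations
of a constant rate \cite{DM}, and special one-dimensional models \cite{JXY}.
Uniqueness is asserted in \cite{O} for all predictable controls, but it fails
in that generality (Proposition \ref{P:ex}).

We prove three results. Theorem \ref{T:uniq} gives uniqueness in law for
Lipschitz coefficients with $\gamma$ bounded away from zero.
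Theorem \ref{T:ver} removes from the verification theorem the hypothesis that a
smooth solution exists. Theorem \ref{T:comp} proves the conjectured comparison
principle for drift control of an elliptic motion, with all three coefficients
interactive. Under the assumptions of \cite{O} alone, comparison between
semicontinuous solutions is false. We do not settle the non-degenerate case in
which $\sigma$ or $\gamma$ is also controlled.

The main step is a coupling of two populations in a variant of the level
construction of Kurtz and Rodrigues \cite{KR}. A change of measure forces their
long-lived lineages to agree, in the spirit of the generalized couplings of
Kulik and Scheutzow \cite{KS} (see also \cite{Han}). In our setting the entropy
cost is bounded but does not vanish, so the coupling gives only absolute
continuity. This suffices, because absolute continuity preserves optimality, an
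observation related to the extremality theory of \cite{JY}. Duality with smooth
subsolutions goes back to Fleming and Vermes \cite{FV}. Our construction of such
subsolutions combines Poissonization with Krylov's mollification argument
\cite{Kr}; smooth particle approximations are used for comparison in
\cite{CGKPR}.

Section \ref{S:set} fixes the setting, Section \ref{S:sup} concerns the
dynamics, and Section \ref{S:ctrl} the control problem. Appendix \ref{A:main}
deduces the theorems from two propositions, which are proved in Appendices
\ref{A:poi} and \ref{A:cpl}.

\section{Model setup}\label{S:set}

\paragraph{State space}
Let $\Mc$ be the space of finite measures on $\R^d$ with the weak topology, and
put $|\lambda|=\lambda(\R^d)$. Fix a bounded Lipschitz map $\kk$ from $\R^d$ to
a separable Hilbert space $\Hb$. For a signed measure $\lambda$, set
$\|\lambda\|=|\la\kk,\lambda\ra|_\Hb$. Adding coordinates to $\kk$ only weakens
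the assumptions below. We may thus suppose that one coordinate is constant and
that $\|\cdot\|$ metrizes $\Mc$.

The distance $\sum_k2^{-k}q_k^{-1}|\la\varphi_k,\lambda-\lambda'\ra|$ of
\cite{O} is at most $C\|\lambda-\lambda'\|$ for
$\kk=(2^{-k/2}\varphi_k/q_k)_k$. Another choice is
$\kk(x)=\delta_x\in H^{-s}(\R^d)$ with $s>d/2+1$. It covers interactions through
convolution with a kernel in $H^s$.

\paragraph{Model parameters}
Fix $T>0$ and a compact set $A$ of actions in a Euclidean space. Throughout,
\[
\theta=(b,\sigma,\gamma):\R^d\times\Mc\times A\to\R^d\times\R^{d\times d'}\times\R_+,
\qquad \psi:\R^d\times\Mc\times A\to\R
\]
are bounded and continuous. The function $\Psi:\Mc\to\R$ is continuous and has
\emph{linear growth}, that is, $|\Psi(\lambda)|\le C(1+|\lambda|)$. The next two
assumptions are in force only where stated.

\begin{Assumption}\label{H1}
The map $\theta$ is Lipschitz in $(x,\lambda)$ for the distance
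$|x-x'|+\|\lambda-\lambda'\|$, uniformly in $a$, and $\gamma\ge\gamma_0>0$.
\end{Assumption}

\begin{Assumption}\label{H2}
The maps $\sigma$ and $\gamma$ do not depend on $a$,
$\sigma\sigma^\top\ge c_0I$ with $c_0>0$, and $a\mapsto b(\cdot,\cdot,a)$ is
continuous for the uniform norm.
\end{Assumption}

\paragraph{Differential calculus}
The linear derivative $\delta_\lambda\phi(t,\lambda,x)$ is the derivative of
$\phi(t,\cdot)$ in the direction $\delta_x$, with no normalization. Let $\Cc$ be
the class of $\phi:[0,T]\times\Mc\to\R$ such that $\phi$, $\partial_t\phi$,
$\delta_\lambda\phi$, $\delta^2_\lambda\phi$ and all spatial derivatives of the
last two are continuous and bounded by polynomials in $|\lambda|$. Put
\[
L^a\varphi=b\cdot D\varphi+\tfrac12\Tr(\sigma\sigma^\top D^2\varphi),\qquad
\Lb^a\phi=L^a\delta_\lambda\phi(t,\lambda,\cdot)(x)
+\tfrac12\gamma\,\delta^2_\lambda\phi(t,\lambda,x,x),
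\]
with the coefficients evaluated at $(x,\lambda,a)$.

\section{The controlled superprocesses}\label{S:sup}

\begin{Definition}
Let $\Rc(t,\lambda)$ be the set of laws of pairs $(\mu,\Gamma)$ with the
following properties. The process $\mu$ is continuous on $[t,T]$ with values in
$\Mc$, $\mu_t=\lambda$, and $\Gamma=ds\,\mu_s(dx)\,\alpha_s(x,da)$ for a
probability kernel $\alpha$. For each $\varphi\in C_b^2(\R^d)$,
\[
\la\varphi,\mu_s\ra-\int_{[t,s]}L^a\varphi\,d\Gamma
\quad\text{is a martingale with quadratic variation}\quad
\int_{[t,s]}\gamma\varphi^2\,d\Gamma
\]
in the filtration of $(\mu,\Gamma)$.
\end{Definition}

The controls are thus relaxed; those of \cite{O} correspond to Dirac kernels.
Note that $\Gamma$ determines $\mu$.

\paragraph{Branching particle systems}
Let $\Theta$ be the closure of the range of $\theta$. An \emph{$N$-system} is a
population of particles of mass $1/N$, with empirical measure $\mu$. Particle
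$i$ carries an action $a_i\in A$ and coefficients
$\theta_i=(b_i,\sigma_i,g_i)\in\Theta$. It moves by
$dx_i=b_i\,dt+\sigma_i\,dB_i$, splits in two at rate $Ng_i/2$, and dies at rate
$Ng_i/2$. The pairs $(a_i,\theta_i)$ are inherited at births. They are updated
at finitely many deterministic times, as Borel functions of the past. We set
$\Gamma=dt\,N^{-1}\sum_i\delta_{(x_i,a_i)}$.

An \emph{approximating sequence from $\lambda$} is a sequence of $N$-systems,
started from Poisson configurations of intensity $N\lambda$, such that
\begin{equation}\label{approx}
\E\int_0^T\frac1N\sum_i|\theta_i-\theta(x_i,\mu_t,a_i)|\,dt\longrightarrow0 .
\end{equation}

We use the following standard facts \cite{RC,P02}. The set $\Rc(t,\lambda)$ is
compact, and it contains a solution for every continuous relaxed feedback.
Approximating sequences are tight, with limit points in $\Rc(0,\lambda)$. The
total mass is a martingale, and its supremum has moments of all orders,
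uniformly in $N$. Mollifying $\kk$ at scale $\sqrt r$ and using the
Burkholder--Davis--Gundy inequality gives
\begin{equation}\label{osc}
\Big\|\sup_{s\le t\le s+r}\|\mu_t-\mu_s\|\Big\|_{L^p}\le C_p(\sqrt r+1/N),
\end{equation}
where $N=\infty$ for superprocesses. Finally, It\^o's formula \cite{O,Li} says
that, for $\phi\in\Cc$ and under any law in $\Rc(t,\lambda)$, the process
$\phi(s,\mu_s)-\int_t^s\partial_t\phi\,dr-\int_{[t,s]}\Lb^a\phi\,d\Gamma$ is a
martingale.

\paragraph{Uniqueness result}

\begin{Theorem}\label{T:uniq}
Suppose that Assumption \ref{H1} holds and that $A$ is a singleton. Then
$\Rc(t,\lambda)$ has exactly one element for every $(t,\lambda)$. More
generally, if $\gamma\ge\gamma_0>0$, every feedback $\hat a$ for which
$\theta(x,\lambda,\hat a(t,x,\lambda))$ is Lipschitz in $(t,x,\lambda)$
determines a unique law.
\end{Theorem}

The matrix $\sigma$ may be degenerate here. The proof is in Appendix
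\ref{A:uniq}.

\section{The control problem}\label{S:ctrl}

The cost and the value function are
\[
J(\sP)=\E^\sP\Big[\int\psi(x,\mu_s,a)\,d\Gamma+\Psi(\mu_T)\Big],\qquad
v(t,\lambda)=\inf_{\sP\in\Rc(t,\lambda)}J(\sP).
\]

\subsection{HJB equation}
The HJB equation is
\begin{equation}\label{HJB}
\HH v:=\partial_tv+\int_{\R^d}\inf_{a\in A}\{\Lb^av+\psi\}\,\lambda(dx)=0,
\qquad v(T,\cdot)=\Psi .
\end{equation}
A \emph{classical subsolution} is a function $w\in\Cc$ with $\HH w\ge0$ and
$w(T,\cdot)\le\Psi$. For such $w$, the process
$\Dc^w_s=\int_t^s\partial_tw\,dr+\int_{[t,s]}(\Lb^aw+\psi)\,d\Gamma$ is
nondecreasing. By It\^o's formula,
\begin{equation}\label{defect}
J(\sP)-w(t,\lambda)=\E^\sP\big[\Dc^w_T+\Psi(\mu_T)-w(T,\mu_T)\big]\ge0 .
\end{equation}
In particular $w\le v$. The verification theorem of \cite{O} treats the case in
which the right-hand side vanishes for some $w$ and $\sP$.

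\begin{Definition}
A \emph{viscosity subsolution} is an upper semicontinuous function $V$ of linear
growth such that $V(T,\cdot)\le\Psi$ and, for all $\phi\in\Cc$, $\HH\phi\ge0$ at
each local maximum of $V-\phi$ in $[0,T)\times\Mc$. A \emph{viscosity
supersolution} is a lower semicontinuous function $V$ of linear growth such that
$V(T,\cdot)\ge\Psi$ and $\HH\phi\le0$ at each such local minimum. A
\emph{viscosity solution} is both.
\end{Definition}

\begin{Theorem}[Verification]\label{T:ver}
The following hold without Assumptions \ref{H1} and \ref{H2}.
\begin{enumerate}[(i)]
\item Optimal laws exist, and there are classical subsolutions $w_N$ converging
pointwise to $v$. Thus $\sP$ is optimal if and only if the right-hand side of
\eqref{defect} tends to $0$ along $(w_N)$.
\item The function $v$ is the smallest viscosity supersolution. Its upper
semicontinuous envelope $v^*$ is a viscosity subsolution.
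\end{enumerate}
\end{Theorem}

\begin{Theorem}[Comparison]\label{T:comp}
Suppose that Assumption \ref{H1} holds, and that either Assumption \ref{H2}
holds or $A$ is a singleton. Every viscosity subsolution $\underline V$ and
supersolution $\overline V$ satisfy
\[
\underline V\le v\le\overline V\quad\text{on }[0,T]\times\Mc .
\]
In particular, $v$ is continuous and is the unique viscosity solution of
\eqref{HJB}.
\end{Theorem}

The proofs are in Appendices \ref{A:ver} and \ref{A:comp}.

\subsection{Examples of non-uniqueness}

Both examples below satisfy the standing assumptions of \cite{O}.

\begin{Proposition}\label{P:ex}
(i) Theorem \ref{T:comp} fails if ellipticity is removed from Assumption
\ref{H2}, even for $\gamma\equiv1$. (ii) Theorem \ref{T:uniq} fails if $\gamma$
is Lipschitz but allowed to vanish.
\end{Proposition}

\begin{proof}
(i) Take $d=1$, $A=[-1,1]$, $b=a$, $\sigma=0$, $\gamma=1$, $\psi=0$, and
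\[
\Psi(\lambda)=\max\{-1,\ \la f,\lambda\ra^2-\la f^2,\lambda\ra|\lambda|\},
\qquad f=\arctan .
\]
Then $\Psi\le0$, with equality exactly on the closed set
$S=\{r\delta_x:r\ge0,\ x\in\R\}$. Let $V=0$ on $[0,T]\times S$ and $V=-1$
elsewhere. Suppose that $V-\phi$ has a local maximum at $(t,r\delta_x)$. Then
$(t,r,x)\mapsto\phi(t,r\delta_x)$ has a local minimum. Hence
$\partial_t\phi\ge0$, $r\,\partial_x\delta_\lambda\phi=0$ and
$r\,\delta_\lambda^2\phi(x,x)\ge0$, so $\HH\phi\ge0$. Off $S$ the function $V$
is locally constant, and constants satisfy the subsolution inequality (Theorem
\ref{T:ver} with a constant terminal cost). So $V$ is a subsolution.

Let $X^\pm$ be independent Feller diffusions started at $1/2$. The process
$X_t^+\delta_t+X_t^-\delta_{-t}$ is admissible, so
$v(0,\delta_0)<0=V(0,\delta_0)$. This process and $(X^+_t+X^-_t)\delta_0$ both
correspond to the feedback $\mathrm{sign}(x)$, which therefore does not
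determine a law.

(ii) Take $d=1$, $b=\sigma=0$, $\lambda_0=\delta_0+\delta_1$ and
$\gamma(\lambda)=1\wedge\|\lambda-\lambda_0\|$. The constant path $\lambda_0$ is
a solution. Let $X$ be the superprocess with $\gamma=1$ started from
$\lambda_0$. Its two masses are independent Feller diffusions, so
$\E[1/\gamma(X_s)]\le Cs^{-1/2}$ on bounded time intervals. The time change of
$X$ by the inverse of $\int_0^\cdot ds/\gamma(X_s)$ is a non-constant solution.
\end{proof}

\section{Conclusion}

Lipschitz interactive branching is well posed when the rate is bounded away from
zero, and the HJB equation characterizes the value of the associated elliptic
drift control problem. If $\sigma$ or $\gamma$ is controlled, Theorems
\ref{T:uniq} and \ref{T:ver} still apply, but our proof of comparison does not.
It copies a control with a small delay $h$, and needs the resulting displacement
to be $O(h)$. We also do not cover coefficients that are Lipschitz only for the
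bounded Lipschitz distance, or that depend on a local density.

\appendix

\section{Proofs of the main results}\label{A:main}

\begin{Proposition}\label{P:poi}
Allow $\Psi$ to be lower semicontinuous with linear growth. There are classical
subsolutions $w_N\to v$ such that
\[
|w_N|\le C(1+|\lambda|)^3\ \text{ uniformly in $N$},\qquad
\lim_{|\lambda|\to\infty}\sup_t\frac{w_N(t,\lambda)}{|\lambda|}=-\infty\
\text{ for each $N$}.
\]
From each $\lambda$ there is an approximating sequence whose limit points are
all optimal.
\end{Proposition}

Under Assumption \ref{H2}, let $q_1,\dots,q_K\in\Pc(A)$, and write
$b(\cdot,q)=\int b(\cdot,a)\,q(da)$, and likewise for $\psi$. A \emph{labelled
superprocess} is an uncontrolled superprocess $\tilde\mu$ on
$\R^d\times\{1,\dots,K\}$ in which labels do not change and the coefficients at
$(x,k)$ are $b(x,\mu,q_k)$, $\sigma(x,\mu)$, $\gamma(x,\mu)$. Here $\mu$ is the
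marginal of $\tilde\mu$ on $\R^d$. It induces the control
$\Gamma=ds\sum_k\tilde\mu_s(dx,k)q_k(da)$. A law in $\Rc(0,\lambda)$ is
\emph{stepwise labelled} if, on each interval of some deterministic partition,
it is induced by a labelled superprocess with random initial state.

\begin{Proposition}\label{P:cpl}
Suppose that Assumption \ref{H1} holds. Let $\sP$ be the limit, along a
subsequence, of an approximating sequence from $\lambda$.
\begin{enumerate}[(a)]
\item If $A$ is a singleton and $\sQ$ is the limit, along the same subsequence,
of another approximating sequence from $\lambda$, then $\sQ\ll\sP$.
\item Under Assumption \ref{H2}, there are stepwise labelled laws converging to
some $\sQ\ll\sP$.
\end{enumerate}
\end{Proposition}

We also need two lemmas. The second is a simple variational principle of the
type in \cite{DGZ}.

\begin{Lemma}\label{L:ac}
If $\sP,\sQ\in\Rc(0,\lambda)$, $\sP$ is optimal and $\sQ\ll\sP$, then $\sQ$ is
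optimal.
\end{Lemma}

\begin{proof}
By \eqref{defect}, $\Dc^{w_N}_T$ and $\Psi(\mu_T)-w_N(T,\mu_T)$ tend to $0$ in
$L^1(\sP)$, hence in $\sQ$-probability. Let
$\tau_N=T\wedge\inf\{s:\Dc^{w_N}_s\ge1\}$. Then $\sQ(\tau_N=T)\to1$, and
\[
w_N(0,\lambda)=\E^\sQ\Big[w_N(\tau_N,\mu_{\tau_N})
+\int_{[0,\tau_N]}\psi\,d\Gamma-\Dc^{w_N}_{\tau_N}\Big].
\]
The integrand is bounded by $C(1+\sup_s|\mu_s|)^3$. Dominated convergence gives
$v(0,\lambda)=J(\sQ)$.
\end{proof}

\begin{Lemma}\label{L:var}
Let $F(t,\lambda)$ be upper semicontinuous, bounded above, and tend to $-\infty$
as $|\lambda|\to\infty$. There is $g\in C_b^\infty(\R^d)$, nonnegative and of
arbitrarily small $C^2$ norm, such that every maximizing sequence of
$F-\la g,\cdot\ra$ is relatively compact. The same holds for measures on
$\R^d\times\{1,\dots,K\}$, with $g$ independent of the label.
\end{Lemma}

\begin{proof}
Let $\chi:\R^d\to[0,1]$ be smooth, equal to $0$ for $|x|\le1$ and to $1$ for
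$|x|\ge2$. Put $\eps_j=2^{-j}\eps$ and $F_0=F$. Choose $(t_j,\lambda_j)$
maximizing $F_{j-1}$ up to $\eps_j/j$. Then choose $R_j\ge1$ so that
$\chi_j=\chi(\cdot/R_j)$ satisfies $\la\chi_j,\lambda_l\ra\le1/j$ for $l\le j$,
and set $F_j=F_{j-1}-\eps_j\la\chi_j,\cdot\ra$. Let $g=\sum_j\eps_j\chi_j$.
Evaluation at $(t_j,\lambda_j)$ gives
$\sup(F-\la g,\cdot\ra)\ge\sup F_{j-1}-3\eps_j/j$. Along a maximizing sequence
the mass is therefore bounded and $\limsup\la\chi_j,\lambda\ra\le3/j$ for every
$j$. Prokhorov's theorem concludes.
\end{proof}

\subsection{Proof of Theorem \ref{T:uniq}}\label{A:uniq}

Take $\psi=0$ and $\Psi$ bounded and continuous. Apply Proposition \ref{P:poi}
to $\Psi$ and to $-\Psi$, and extract a common subsequence. We obtain a
minimizer $\sP$ and a maximizer $\sQ$ of $\E[\Psi(\mu_T)]$. Proposition
\ref{P:cpl}(a) gives $\sQ\ll\sP$, so $\sQ$ is also a minimizer by Lemma
\ref{L:ac}. Thus the law of $\mu_T$ is unique, for every $T$ and $\lambda$.
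Uniqueness of the law of the process follows by conditioning
\cite[Theorem 4.4.2]{EK}. For a time-dependent feedback, add time as a spatial
coordinate. \qed

\subsection{Proof of Theorem \ref{T:ver}}\label{A:ver}

Part (i) follows from Proposition \ref{P:poi} and \eqref{defect}. In particular
$v=\sup_Nw_N$ is lower semicontinuous. Let $\tau$ be a stopping time and
$\sP\in\Rc(t,\lambda)$. It\^o's formula for $w_N\le v$ gives, in the limit,
\begin{equation}\label{DPP}
v(t,\lambda)\le\E^\sP\Big[\int_{[t,\tau]}\psi\,d\Gamma+v(\tau,\mu_\tau)\Big].
\end{equation}
Each $w_N(\tau,\mu_\tau)$, and hence $v(\tau,\mu_\tau)$, is at most the
conditional expected cost after $\tau$. So equality holds in \eqref{DPP} when
$\sP$ is optimal.

Suppose that $v-\phi$ has a local minimum at which $\HH\phi>0$. The function
$\HH\phi$ is continuous. It\^o's formula under an optimal law, up to the exit
time of a small neighbourhood, then contradicts equality in \eqref{DPP}.

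Suppose that $v^*-\phi$ has a local maximum at $(t,\lambda)$ at which
$\HH\phi<0$. Approximating a measurable minimizer in $L^1(\lambda)$, we find a
continuous $q:\R^d\to\Pc(A)$ and $\eps>0$ such that
$\partial_t\phi+\iint(\Lb^a\phi+\psi)\,q(x,da)\,\lambda(dx)<-\eps$ in a
neighbourhood of $(t,\lambda)$. Use this feedback from points
$(t_k,\lambda_k)\to(t,\lambda)$ along which $v\to v^*(t,\lambda)$. By
\eqref{osc} the mean exit times are bounded below, which contradicts
\eqref{DPP}. Also $v^*(T,\cdot)\le\Psi$ by \eqref{osc}.

Finally, let $\overline V$ be a supersolution with $\sup(w_N-\overline V)>0$ for
some $N$. For small $\beta>0$ and smaller $g$ as in Lemma \ref{L:var}, the
function $w_N-\beta(T-t)-\la g,\cdot\ra-\overline V$ attains a positive maximum.
At that point $t<T$, and the mass is bounded independently of $g$. The
supersolution inequality gives $0\ge\beta-C\|g\|_{C^2}$, a contradiction. Hence
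$v\le\overline V$. \qed

\subsection{Proof of Theorem \ref{T:comp}}\label{A:comp}

\textbf{Step 1.} We claim that, for $t_0<t_1\le T$, every labelled superprocess
satisfies
\begin{equation}\label{lift}
\E\,\underline V(t_0,\mu_{t_0})\le
\E\Big[\int_{[t_0,t_1]}\psi\,d\Gamma+\underline V(t_1,\mu_{t_1})\Big].
\end{equation}
By conditioning, we may suppose that $\tilde\mu_{t_0}$ is deterministic. Regard
the label as a $(d+1)$-th coordinate and interpolate the coefficients in it.
Theorem \ref{T:uniq} shows that the law of $\tilde\mu$ is unique. Apply
Proposition \ref{P:poi} with horizon $t_1$ and costs $-\psi$ and
$-\underline V(t_1,\cdot)$. The right-hand side of \eqref{lift} is then a limit
of values $W(t_0,\tilde\mu_{t_0})$. Here each $W$ is a smooth supersolution of
the labelled linear equation, grows superlinearly, and satisfies
$W(t_1,\tilde\lambda)\ge\underline V(t_1,\lambda)$, with $\lambda$ the marginal
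of $\tilde\lambda$. It suffices to prove $\underline V\le W$.

Otherwise $F=\underline V(t,\lambda)-W(t,\tilde\lambda)-\beta(t_1-t)$ has a
positive supremum for some $\beta>0$. Choose $g$ by Lemma \ref{L:var}, small
enough that $F-\la g,\cdot\ra$ also has a positive supremum. Write
$\tilde\lambda(dx,k)=p_k(x)\lambda(dx)$ and
\[
\Ent(\tilde\lambda)=\int\sum_kp_k\log p_k\,d\lambda\in[-|\lambda|\log K,0].
\]
This function is lower semicontinuous, since it is the supremum of
$\la f,\tilde\lambda\ra$ over $f\in C_b$ with $\sum_ke^{f(\cdot,k)}\le1$. For
$\rho\in(0,1)$, Lemma \ref{L:var} gives $g_\rho$ with $\|g_\rho\|_{C^2}\le\rho$
and a maximum point $(t,\tilde\lambda)$ of $F-\la g+g_\rho,\cdot\ra-\rho\Ent$.
Its mass is bounded independently of $g$ and $\rho$. As $\rho\to0$, these points
form a maximizing sequence for $F-\la g,\cdot\ra$. Along a subsequence they
converge and satisfy $t<t_1$.

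Put $\varphi_k=\delta_\lambda W(t,\tilde\lambda,(\cdot,k))$ and
$\bar\varphi=-\rho\log\sum_ke^{-\varphi_k/\rho}$. With $\lambda$ fixed, the
first-order condition in $p$ and the convexity of $\Ent$ show that $p$ minimizes
$\int\sum_kp_k(\varphi_k+\rho\log p_k)\,d\lambda$. Hence
$p_k=e^{(\bar\varphi-\varphi_k)/\rho}$ $\lambda$-a.e. Define $p_k$ everywhere by
this formula, so that it is smooth and bounded away from $0$. With this $p$
frozen, the function
\[
\phi(s,\lambda')=W(s,p\lambda')+\rho\Ent(p\lambda')+\beta(t_1-s)
+\la g+g_\rho,\lambda'\ra
\]
is a test function, and $\underline V-\phi$ has a maximum at $(t,\lambda)$. So
$\HH\phi\ge0$ there. At this point $\delta_\lambda\phi=\bar\varphi+g+g_\rho$,
and
\[
D\bar\varphi=\sum_kp_kD\varphi_k,\qquad
D^2\bar\varphi=\sum_kp_kD^2\varphi_k
-\frac1\rho\sum_kp_k(D\varphi_k-D\bar\varphi)^{\otimes2}.
\]
Let $y^2=\sum_kp_k|D\varphi_k-D\bar\varphi|^2$. Bound the infimum over $a$ by the
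average under $\sum_kp_kq_k$. Ellipticity and $Cy-c_0y^2/(2\rho)\le C'\rho$ give
\begin{equation}\label{first}
\inf_a\{L^a\bar\varphi+\psi\}\le
\sum_kp_k\{L^{q_k}\varphi_k+\psi(\cdot,q_k)\}+C'\rho .
\end{equation}

For the branching term, put
$W_{kl}(x,x')=\delta^2_\lambda W(t,\tilde\lambda,(x,k),(x',l))$ and
$G_{kl}=W_{kk}+W_{ll}-W_{kl}-W_{lk}$. Then
\begin{equation}\label{second}
\delta_\lambda^2\phi(x,x)=\sum_kp_kW_{kk}(x,x)-\sum_{k<l}p_kp_lG_{kl}(x,x).
\end{equation}
Let $\pi=p_kp_l\lambda$ and let $E$ be a Borel set. Add $sp_kp_l\1_E$ to $p_k$
and subtract it from $p_l$. The second-order condition at $s=0$ gives
$\iint_{E^2}G_{kl}\,d\pi\,d\pi\ge-\rho\,\pi(E)$.

Fix $\eps>0$. Since the maximum points converge, there are finitely many
disjoint sets $E$, independent of $\rho$, that carry all but $\eps$ of the mass
of $\lambda$ and such that $G_{kl}$ oscillates by at most $\eps$ on each $E^2$.
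Dividing by $\pi(E)$ and summing, we get
$\int G_{kl}(x,x)\,\pi(dx)\ge-\rho\,\#\{E\}-C\eps$. The lower limit of this
integral as $\rho\to0$ is thus nonnegative.

Now combine \eqref{first}, \eqref{second} and the inequality satisfied by $W$.
We obtain $0\le\HH\phi\le-\beta+C\|g\|_{C^2}+o(1)$, which is false for small
$g$. This proves \eqref{lift}. For $K=1$ ellipticity was not used, so
$\underline V\le v$ when $A$ is a singleton.

\smallskip\noindent\textbf{Step 2.} Suppose that Assumption \ref{H2} holds.
Summing \eqref{lift} over a partition gives $\underline V(0,\lambda)\le J(\sQ')$
for every stepwise labelled law $\sQ'$. Take an optimal $\sP$ from Proposition
\ref{P:poi}, and then $\sQ\ll\sP$ from Proposition \ref{P:cpl}(b). The cost $J$
is continuous on the compact set $\Rc(0,\lambda)$, so
$\underline V(0,\lambda)\le J(\sQ)$. By Lemma \ref{L:ac}, $J(\sQ)=v(0,\lambda)$.
Other initial times are treated in the same way, so $\underline V\le v$. The
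inequality $v\le\overline V$ is in Theorem \ref{T:ver}. Taking
$\underline V=v^*$ shows that $v$ is continuous. \qed

\section{Smooth subsolutions: proof of Proposition \ref{P:poi}}\label{A:poi}

\textbf{Step 1: a penalized particle problem.}
Let $K=N^{1/4}$, with $N$ large. For $\vartheta\in\Theta$, define
\begin{align*}
\ell_K(x,\lambda,a,\vartheta)&=\inf_{x',\lambda',a'}\big\{\psi(x',\lambda',a')
+K\big(|x-x'|+\|\lambda-\lambda'\|+|a-a'|
+|\vartheta-\theta(x',\lambda',a')|\big)\big\},\\
\Psi_K(\lambda)&=\inf_{\lambda'}\{\Psi(\lambda')+K\|\lambda-\lambda'\|\}.
\end{align*}
Both functions are $K$-Lipschitz. As $K\to\infty$, $\Psi_K$ increases to $\Psi$.
The function $\ell_K$ increases to $\psi$ on the graph
$\{\vartheta=\theta(x,\lambda,a)\}$ and to $+\infty$ off it.

For $t\in[-1,T]$ and $\xi=N^{-1}\sum_i\delta_{x_i}$, let $U(t,\xi)$ be the
infimum of $\E[\int_t^TN^{-1}\sum_i\ell_K(x_i,\mu_s,a_i,\theta_i)\,ds
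+\Psi_K(\mu_T)]$ over $N$-systems started from $\xi$ at time $t$. Then
$-C(1+|\xi|)\le U\le C_N(1+|\xi|)$.

Any strategy can be used after translating each initial particle together with
its descendants. Moving the particles by at most $\delta$ thus changes its cost,
and hence $U$, by at most $C_N\delta(1+|\xi|)^2$. In particular, on a compact
set of configurations finitely many strategies and their translates are nearly
optimal, so no measurable selection is needed. By time homogeneity, changing $t$
by $\delta\le1$ changes $U$ by at most $C_N\sqrt\delta(1+|\xi|)^2$.

Let $\bar U$ be obtained by mollifying $U$ at scale $\delta$, in each $x_i$ and
backwards in $t$. Keep arbitrary values $(a_i,\theta_i)$ for a short time and
continue almost optimally. Average the resulting inequality over the
translations in the mollification, and let the time tend to $0$. With $L_i$ the
generator with coefficients $(b_i,\sigma_i)$ acting on $x_i$, we get
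\begin{multline}\label{part}
\partial_t\bar U+\sum_iL_i\bar U+\sum_i\frac{Ng_i}2
\Big[\bar U\big(\xi+\tfrac1N\delta_{x_i}\big)-2\bar U(\xi)
+\bar U\big(\xi-\tfrac1N\delta_{x_i}\big)\Big]\\
+\frac1N\sum_i\ell_K(x_i,\xi,a_i,\theta_i)\ge-C_N\delta(1+|\xi|)^3 .
\end{multline}
The error has two sources: the translation of $\ell_K$, and the fact that two
newborn particles share one translation. The Lipschitz bounds control both.
Choose $\delta$ so that $C_N\sqrt\delta\le1/N$.

\smallskip\noindent\textbf{Step 2: Poissonization.}
Let $N\Xi$ be a Poisson measure of intensity $N\lambda$, and set
$w(t,\lambda)=\E\,\bar U(t,\Xi)$. Then $w\in\Cc$ and
\[
\delta_\lambda w(t,\lambda,x)=N\,\E\big[\bar U(t,\Xi+\tfrac1N\delta_x)
-\bar U(t,\Xi)\big].
\]
Likewise, $\delta_\lambda^2w$ is $N^2$ times the expected second difference.
Given a measurable map $a(\cdot)$, use \eqref{part} at $\xi=\Xi$ with
$a_i=a(x_i)$ and $\theta_i=\theta(x_i,\lambda,a_i)$. By Mecke's formula, the
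expectation of its first line is exactly
$\partial_tw+\int\Lb^{a(x)}w\,\lambda(dx)$. Since
$\E\|\Xi-\lambda\|^2\le C|\lambda|/N$ and $\ell_K\le\psi$ on the graph,
\[
\HH w\ge-CN^{-1/4}(1+|\lambda|)^3,\qquad
w(T,\lambda)\le\Psi(\lambda)+CN^{-1/4}(1+|\lambda|)^3 .
\]
For large $C'$, the function $w_N=w-CN^{-1/4}e^{C'(T-t)}(1+|\lambda|)^3$ is
therefore a classical subsolution. The growth bounds follow from those of $U$
and from $w_N\le v\le C(1+|\lambda|)$.

\smallskip\noindent\textbf{Step 3: the limit.}
Fix $\lambda$ and, by time homogeneity, take $t=0$. Choose $N$-systems started
from $\Xi$ whose penalized cost is $w_N(0,\lambda)+o(1)\le v(0,\lambda)+o(1)$.
Record $\theta_i$ as an additional variable in $\Gamma$, and consider any
convergent subsequence.

For fixed $K_0$, the cost of the limit computed with $(\ell_{K_0},\Psi_{K_0})$
is at most $\liminf w_N(0,\lambda)$. Letting $K_0\to\infty$ shows that the
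limiting occupation measure is carried by the graph of $\theta$. This gives
\eqref{approx}. It also shows that the limit $\sP\in\Rc(0,\lambda)$ satisfies
$J(\sP)\le\liminf w_N(0,\lambda)\le v(0,\lambda)$. So $\sP$ is optimal and
$w_N(0,\lambda)\to v(0,\lambda)$. \qed

\section{The coupling: proof of Proposition \ref{P:cpl}}\label{A:cpl}

\subsection{Levels}

Put $\kappa=\gamma_0/4$. In a \emph{population with ceiling $N$}, each particle
carries a level $u\in(0,N)$. For a particle with branching coefficient $g$:
\begin{itemize}
\item the level follows $\dot u=\kappa u^2$, and doubles at rate
$\frac43(g-2\kappa)u$;
\item at rate $g\,dz$, a child with level $z\in(u,N)$ is born at the same
position;
\item the particle is removed when its level leaves $(0,N)$.
\end{itemize}
After a birth, parent and child receive new names in random order. The
\emph{visible history} records everything except the levels. A \emph{family}
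consists of the descendants of one initial particle. This is the construction of
\cite{KR}, except that part of the drift of the levels is replaced by jumps.
Only jump rates then depend on $g$.

\begin{Lemma}\label{L:lev}
Suppose that the coefficients are determined by the visible history, and that
the initial levels are independent given the initial visible data. Given the
visible history up to time $t$, the levels in different families are
independent. In a family whose founder has a uniform level, the levels at time
$t$ are i.i.d.\ uniform on $(0,N)$, and the visible rates of splitting and of
death are both $Ng/2$.
\end{Lemma}

\begin{proof}
Given the visible history, the coefficients are known. The unnormalized
conditional law of the levels is therefore a product over families, and it can
be updated particle by particle. For the density $1$, the flux of levels through
$z$ is
\[
\kappa z^2+\tfrac43(g-2\kappa)\int_{z/2}^zu\,du=gz^2/2 .
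\]
Between visible events, a constant density thus decays at rate $gz+g(N-z)=gN$,
so it stays constant. Deaths occur at rate $N^{-1}gN^2/2$. Births produce the
two levels with constant intensity $g/N$ on $\{u<z\}$. Their total rate is
$Ng/2$, and the random naming makes the two levels uniform on the square.
\end{proof}

The proof is unchanged if the visible history includes the levels at which
particles exit, or auxiliary processes whose dynamics do not involve the hidden
levels. In particular, for $z<N$, the particles below $z$ form a population with
ceiling $z$, and everything above $z$ may be declared visible.

\subsection{Construction}

Let $n$ be large and $N\ge M:=n^4$. We shall let $N\to\infty$ and then
$n\to\infty$. Put $h=1/(\kappa n)$ and $t_j=jh$. Along lines of descent, $1/u$
decreases at speed at least $\kappa$. Hence
\begin{equation}\label{range}
\text{the ancestor at time $t-h$ of a particle alive at time $t$ has level
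below $n$.}
\end{equation}

We construct two populations $\mu,\nu$ with ceiling $N$, under two probabilities
$P,Q$. The population $\mu$ has positions $x_i$ and coefficients
$(b_i,\sigma_i,g_i)$, given by the strategy of the $N$-system that approximates
$\sP$. The population $\nu$ has positions $y_i$ and coefficients
$(b_i',\sigma_i',g_i')$. In case (a), these are given by the strategy that
approximates $\sQ$. Case (b) is described below. Both populations start from the
same Poisson configuration of intensity $\lambda(dx)\,du$.

\paragraph{Branching}
A \emph{pair} consists of one particle from each population, with a common level
below $M$ and a common Brownian motion. Initially all particles below $M$ are
paired. An unpaired particle below $M$ is a \emph{single}. Unpaired particles,
and births above $M$, follow the rules of their own population with independent
noises.

For a pair at level $u$, put $\eta=g'-g$. Give each possible event a weight:
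\[
\omega=\1_{\{u\ge n\}}\ \text{ for a doubling},\qquad
\omega=\1_{\{z\ge n\}}+\frac z{3n}\1_{\{u<n\le z<2n,\ |\eta|\le\gamma_0/4\}}\
\text{ for a birth at $z<M$}.
\]
The two members perform the event at the rates corresponding to the coefficients
\[
(g,\ g+\omega\eta)\ \text{ under }P,\qquad(g'-\omega\eta,\ g')\ \text{ under }Q .
\]
They perform it together at the smaller rate, and one member performs the excess
alone. A joint birth creates a pair, with the same random naming in both
populations. A lone birth creates a single, and a lone doubling dissolves the
pair. The term $z/(3n)$ is chosen to produce the cancellation \eqref{zero}
below.

All particles below level $n$ remain paired. These pairs form the
\emph{backbone} $\sB_t$. The rates under $P$ and $Q$ differ only for joint
events of backbone pairs.

\paragraph{Motion in case (b)}
Choose a finite set of labels in $\Pc(A)$ that is $1/n$-dense, simultaneously
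for the Wasserstein distance and for the uniform norm of $b(\cdot,\cdot,q)$.

Let $t\in[t_j,t_{j+1})$ with $j\ge2$. By \eqref{range}, the ancestors of a
particle of $\nu$ during $[t_{j-2},t_{j-1}]$ belong to the backbone. Its label
$q_i$ is a $1/n$-approximation of the time distribution of the actions used by
their partners during that interval. Its coefficients are
$\theta(y_i,\nu_t,q_i)$. For a particle of $\mu$, let $\bar b_i$ be the average
drift of its ancestors over $[t_{j-2},t_{j-1}]$. For $j\le1$, use a fixed label
$q_0$ and put $\bar b_i=b(x_i(0),\mu_0,q_0)$. Here and below, $x_i(s)$ refers to
the ancestor at time $s$.

On the backbone, $y_i$ is driven by $dB_i'=dB_i-\chi_i\,dt$, where
\[
\chi_i=\sigma_i'^\top(\sigma_i'\sigma_i'^\top)^{-1}(b_i'-\bar b_i).
\]
The $B_i$ are Brownian motions under $P$, and the $B_i'$ are Brownian motions
under $Q$. In case (a) we put $\chi_i=0$.

For fixed $N$, the jump rates per particle are bounded. Between jumps the
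equations under $P$ are Lipschitz, and $\chi_i$ is bounded. So $P$ is well
defined, and Girsanov's theorem defines the equivalent probability $Q$.

\paragraph{Filtrations}
Let $\Kc_t$ be the joint history with only the values of the levels below $n$
hidden, and let $Z_t=dQ/dP$ on $\Kc_t$. By Lemma \ref{L:lev} with ceiling $n$,
the backbone is critical in this filtration: under $Q$, a pair splits, and
leaves the backbone, at the same rate $ng'/2$.

For $t\in[t_j,t_{j+1})$ put $t^\circ=t_{j-1}$. If $j=0$, put $t^\circ=0$ and
read $\Kc_{t^\circ}$ as trivial. Let $I_t$ be the set of particles of $\mu$
below $M$. Let $\Gc_t$ be generated by $\Kc_{t^\circ}$ and the history of $\mu$
with the values of the levels below $M$ hidden. Let $\Hc_t$ be generated by
$\Kc_{t^\circ}$ and the visible history of $\nu$. Then:
\begin{enumerate}[({E}1)]
\item Under $P$, $\mu$ is the given $N$-system. Given $\Gc_t$, the levels in
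$I_t$ are i.i.d.\ uniform on $(0,M)$.
\item Under $Q$, given $\Hc_t$, the levels of $\nu$ are i.i.d.\ uniform on
$(0,N)$. In this filtration its particles split and die at rate $Ng_i'/2$.
\end{enumerate}
Indeed, given $\Kc_{t^\circ}$, the population $\mu$ under $P$, and $\nu$ under
$Q$, evolves autonomously on $[t^\circ,t_{j+1})$, because all labels used there
are already known. The levels at time $t^\circ$ are conditionally independent,
and uniform on $(0,n)$ on the backbone. If $j\ge1$ and a family survives until
$t$, its likelihood vanishes for founder levels at least $n$, by \eqref{range}.
Its conditional law is thus the same as for a founder that is uniform up to the
ceiling. Lemma \ref{L:lev} now applies. For $j=0$ it applies directly.

\subsection{Estimates}

In case (b), let $\zeta_i(t)=\int_0^t(\bar b_i-b_i)\,ds$ along the lineage. In
case (a), let $\zeta_i=0$. The integral telescopes, so $|\zeta_i|\le Ch$. For a
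pair, put $e_i=y_i-x_i-\zeta_i$. Then $e_i(0)=0$ and
\begin{equation}\label{de}
de_i=(\sigma_i'-\sigma_i)\,dB_i+\beta_i\,dt,\qquad
\beta_i=\begin{cases}b_i'-b_i&\text{in case (a)},\\
(b_i'-\bar b_i)\1_{\{u_i\ge n\}}&\text{in case (b)}.\end{cases}
\end{equation}
Set
\[
D_t=\|\mu_t-\nu_t\|,\qquad\Ec_t=\frac1n\sum_{i\in\sB_t}|e_i|^2,\qquad
\Delta_t=D_t+\Ec_t^{1/2}+\frac1n .
\]
Let $\err_t$ be the sum of the coefficient errors appearing in \eqref{approx},
over the particles below $M$ in both populations.

Fix $R>|\lambda|+2$, and put $c=1/20$ and $\eps=n^{-1+c}$. Let $\tau$ be the
first time at which one of the following fails:
\begin{equation}\label{stop}
|\mu_t|\le R,\quad\#\sB_t\le Rn,\quad\tfrac1n\le Z_t\le n,\quad
\Ec_t\le n^{-2+c},\quad D_t\le\eps,\quad\int_0^t\err_s\,ds\le n^{-10}.
\end{equation}
This is a $\Kc$-stopping time. In this subsection constants may depend on $R$,
but not on $n$ or $N$. Our aim is the entropy bound \eqref{ent}.

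We use two conventions. First, coefficient errors enter below only through time
integrals of $\err$ multiplied by at most $Cn^2$. (The coefficients are bounded,
so squares of errors are controlled by first powers.) By \eqref{stop} these
terms are negligible, and we omit them.

Second, for $\Kc_t$-measurable $X_t$ we write $X_t\prec y$, or
$X_t=O_\prec(y)$, if
\[
\|X_t\1_{\{t<\tau\}}\|_{L^p}\le C_{p,\delta}\,n^\delta y
\quad\text{for all }p<\infty,\ \delta>0,
\]
uniformly in $t$, $N$ and the other parameters. Since $1/n\le Z_t\le n$ before
$\tau$, this has the same meaning under $P$ and under $Q$.

\smallskip\noindent\textbf{Step 1: bounds along all lineages.}
Let $f(u)=(M/(u\vee1))^p$. For $u\ge1$, the motion of the level contributes at
most $-p\kappa uf(u)$ to the drift of $f$, and births contribute at most
$Cuf(u)/(p-1)$. For $u<1$, births contribute at most $Cf(u)$. Fix $p$ large.

Let $F_i\ge0$ be a continuous local supermartingale along lineages, with
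$F_i(0)=1$. Then $e^{-Ct}\sum_{u_i<M}f(u_i)F_i$ is a supermartingale in the full
filtration. Since $f\ge1$ below $M$,
\[
P\Big(\sup_{t\le T}\max_{u_i<M}F_i>x\Big)\le n^C/x .
\]
Apply this to exponential martingales. All displacements of lineages below $M$
over times at most $3h$ are then $\prec n^{-1/2}$. By \eqref{osc}, so are the
increments of $\mu$ and $\nu$ over such times.

Before $\tau$, we have $|\sigma'_i-\sigma_i|\le C(|e_i|+\eps)$. In case (a),
$\beta_i$ obeys the same bound, and we put $\tilde e_i=e_i$. In case (b),
$|\int\beta_i|\le Ch$ by \eqref{range}, and we put
$\tilde e_i=e_i-\int\beta_i$. Take
$F_i=e^{-C_kt}(1+|\tilde e_i|^2/\eps^2)^k$ with $k$ arbitrarily large, stopped
at $\tau$ or when the lineage ceases to be paired. This gives
$\max_i|e_i|\prec\eps$.

In case (b), for $j\ge2$,
\begin{equation}\label{bbar}
|b_i'-\bar b_i|(t)\le\frac1n+\frac Ch\int_{t_{j-2}}^{t_{j-1}}
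\big(|y_i(t)-x_i(s)|+\|\nu_t-\mu_s\|\big)\,ds\prec n^{-1/2}.
\end{equation}
For $j\le1$ the same holds with the average replaced by the value at $s=0$.
Returning to \eqref{de} with exponential martingales, we find in both cases that
$\max_i|e_i(t)-e_i(t^\circ)|\prec\eps n^{-1/2}$.

The quantity $\hat e_i=e_i(t^\circ)+\zeta_i(t)$ is defined for every $i\in I_t$
and is $\Gc_t$-measurable. We have shown
\begin{equation}\label{ehat}
\max_{I_t}|\hat e_i|\prec\eps,\qquad
\max_{\rm pairs}|y_i-x_i-\hat e_i|\prec\eps n^{-1/2}\le n^{-1-c}.
\end{equation}

\smallskip\noindent\textbf{Step 2: sampling.}
Let $\mu^M,\nu^M$ be the empirical measures, with weights $1/M$, of the
particles below $M$. Lemma \ref{L:lev}, (E2) and Rosenthal's inequality in $\Hb$
\cite{Pin} give
\begin{equation}\label{top}
\|\mu_t-\mu_t^M\|+\|\nu_t-\nu_t^M\|\prec M^{-1/2}=n^{-2}.
\end{equation}
By (E1), for $\Gc_t$-measurable $f_i$ and $z\in[n,M]$,
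\begin{equation}\label{samp}
\frac1z\sum_{i\in I_t,\,u_i<z}f_i=\frac1M\sum_{i\in I_t}f_i+O_\prec(yz^{-1/2})
\qquad\text{whenever }\max_i|f_i|\prec y .
\end{equation}
Use this at the levels $z$ and $n$, with $f_i=1$ and with $f_i=|\hat e_i|$.
Since $|\eta_i|\le C(|y_i-x_i|+D_t)$, we obtain
\begin{equation}\label{eta}
\frac1z\sum_{i\in I_t,\,u_i<z}|\hat e_i|\le C\Big(\Ec_t^{1/2}+\frac1n\Big)
+O_\prec(n^{-1-c}),\qquad
\frac1z\sum_{{\rm pairs},\,u_i<z}|\eta_i|\le C\Delta_t+O_\prec(n^{-1-c}).
\end{equation}

\smallskip\noindent\textbf{Step 3: counting singles.}
For $z\in[n,M]$, let $S_t(z)$ be $1/z$ times the number of singles below $z$.
Put $F(t)=n^{-2}+\sup_{s\le t}\E^Q[\Delta_s^2;\,s<\tau]$. We claim that
\begin{equation}\label{S}
S_t(z)\prec\eps,\qquad
\E^Q[S_t(z);\,t<\tau]\le C\big(1+\log(z/n)\big)F(t)^{1/2}.
\end{equation}

Consider a family with constant coefficient $g$ and founder level $u$. Let
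$m^g(r,u)$ be $1/z$ times its expected number of particles below $z$ at time
$r$. By Lemma \ref{L:lev}, $\int_0^\infty m^g(r,u)\,du=1$. The founder
contributes at most $1/z$ to $m^g$, and the children born during $ds$ contribute
at most $g\,ds$ with their descendants. So $m^g\le1/z+gr$. With
$z_r=z\wedge(\kappa r)^{-1}$, it follows that
\begin{equation}\label{m}
0\le m^g(r,u)\le\frac C{z_r}\1_{\{u<z_r\}},\qquad
\int_0^hz_r\,dr=\frac{1+\log(z/n)}\kappa .
\end{equation}
Note that $z_r\ge n$ for $r\le h$. The backward equation for $m^g$ depends on
$g$ only through the term $g\Jc m$, where
\[
\Jc m(u)=\tfrac43u\big(m(2u)-m(u)\big)+\int_u^\infty m,
\qquad|\Jc m^g(r,\cdot)|\le C\1_{(0,z_r)} .
\]

Fix $t$ and put $t_-=(t-h)^+$. For a particle descending from a pair at time
$t_-$, let $\hat x_i$ be the position at that time of the $\mu$-member of the
pair. Put $\hat g_i=\gamma(\hat x_i,\mu_{t_-})$ and $m_i=m^{\hat g_i}$. For
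$s\in[t_-,t]$ and $r=t-s$, consider
\[
X_s=\sum_{\rm singles}m_i(r,u_i(s)).
\]
The sum runs over singles created after $t_-$; the others disappear by time $t$.
So $X_{t_-}=0$ and $X_t=S_t(z)$.

A pair has lone doublings at rate at most $\frac43|\eta|u$, and lone births at
rate at most $\frac53|\eta|\,dz$. By \eqref{m}, the creation of singles
contributes at most $C\sum_{{\rm pairs},\,u_i<z_r}|\eta_i|$ to the drift of $X$.
An existing single with branching coefficient $g$ contributes
$(g-\hat g_i)\Jc m_i$, and $\max|g-\hat g_i|\prec n^{-1/2}$ by Step 1. The jumps
of $X$ are at most $C/z_r\le Ch$. Each single below $z_r$ causes jumps at rate
at most $Cz_r$. With \eqref{eta}, we get
\begin{align}
\text{drift of }X&\le Cz_r\big[\Delta_s+O_\prec(n^{-1-c})
+O_\prec(n^{-1/2})\,S_s(z_r)\big],\label{drift}\\
\tfrac d{ds}\la X\ra_s&\le C\big[\Delta_s+O_\prec(n^{-1-c})+S_s(z_r)\big],
\label{qv}
\end{align}
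where $\la X\ra$ is the predictable bracket of the martingale part.

Let $\Sigma=\sup_{t,z}\|S_t(z)\1_{\{t<\tau\}}\|_{L^p}$, which is at most
polynomial in $n$. The factor $O_\prec(n^{-1/2})$ exceeds $n^{-1/3}$ with
probability smaller than any power of $n$. Stop $X$ at $\tau$ and apply the
Burkholder--Rosenthal inequality. This gives
\[
\Sigma\le C_p\big[(\eps+n^{-1/3}\Sigma)\log n+\sqrt{h(\eps+\Sigma)}+h\big].
\]
Hence $\Sigma\le C_p\eps\log n$, the first claim in \eqref{S}. Taking
expectations in \eqref{drift} and using \eqref{m} then gives the second.

\smallskip\noindent\textbf{Step 4: cancellation.}
Give the sign $+$ to the singles of $\nu$ and the sign $-$ to those of $\mu$.
Put $Y_t=M^{-1}\sum_{\rm singles}\pm\kk(\hat x_i)$. By Step 1, \eqref{top} and
\eqref{S},
\begin{equation}\label{nu}
\la\kk,\nu_t\ra=\hat\kk_t+Y_t+O_\prec(n^{-1-c}),\qquad
\hat\kk_t=\frac1M\sum_{i\in I_t}\kk(x_i+\hat e_i).
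\end{equation}
Together with \eqref{top} and \eqref{eta}, this gives
\begin{equation}\label{D}
D_t\le C\big(\Ec_t^{1/2}+1/n\big)+|Y_t|+O_\prec(n^{-1-c}).
\end{equation}

Take $z=M$ in Step 3, and replace $X$ by the $\Hb$-valued process
$\sum\pm\kk(\hat x_i)m_i(r,u_i(s))$, which ends at $Y_t$. The bound on the jumps
and \eqref{qv} still hold. The existing singles contribute
$O_\prec(z_rn^{-1-c})$ to the drift. The creation of singles contributes
\[
\Lambda_s=\sum_{\rm pairs}\eta_i\,\kk(\hat x_i)\,\phi_i(u_i),
\]
where, with $m=m_i(r,\cdot)$,
\[
\phi_i(u)=\tfrac43u\big(m(2u)-m(u)\big)\1_{\{u\ge n\}}+\int_{u\vee n}^\infty m
+\1_{\{u<n\}}\int_n^{2n}\frac z{3n}m(z)\,dz .
\]
We have ignored the restriction $|\eta|\le\gamma_0/4$ in $\omega$, at a cost of
at most $C\sum_{\sB_s}\eta_i^2\prec n\eps^2$. We have
$|\phi_i|\le C\1_{(0,z_r)}$, and
\begin{equation}\label{zero}
\int_0^M\phi_i=\Big(\frac13\int_{2n}^\infty-\frac43\int_n^\infty
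+\int_n^\infty+\frac13\int_n^{2n}\Big)z\,m(z)\,dz=0 .
\end{equation}
We claim that
\begin{equation}\label{bias}
\Lambda_s\prec z_r\,n^{-1-c}.
\end{equation}

If the $\eta_i$ were $\Gc_s$-measurable, this would follow from (E1) and
\eqref{zero}. They depend on the levels through $Y_s$, so we use a union bound
over the possible values of $Y_s$. In what follows we discard subsets of
$\{s<\tau\}$ whose probability is smaller than any power of $n$.

By \eqref{S}, the vector $Y_s/(\eps n^c)$ lies in the convex hull of
\[
\{0\}\cup\{\pm\kk(x_i(s_-)):i\in I_{s_-}\}.
\]
This set is $\Gc_s$-measurable and has at most $CM$ elements. By Maurey's
sampling argument \cite{Pis}, any point of its convex hull is within $Cl^{-1/2}$
of an average of $l$ of its elements. Take $l=\lceil n^{6c}\rceil$. Then $Y_s$
is within $C\eps n^{c-3c}=Cn^{-1-c}$ of a $\Gc_s$-measurable set $\mathcal V$ of
at most $(CM)^l$ vectors, each of norm at most $C\eps n^c$.

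Regard $\gamma$ as a Lipschitz function of $(x,\la\kk,\lambda\ra)$, and extend
it to $\R^d\times\Hb$. For $V\in\mathcal V$, put
\[
\Lambda^V=\sum_{i\in I_s}\big[\gamma(x_i+\hat e_i,\hat\kk_s+V)
-\gamma(x_i,\mu_s)\big]\,\kk(\hat x_i)\,\phi_i(u_i).
\]
Here $\hat x_i=x_i(t_-)$, $\hat g_i$ and $\phi_i$ are defined for all
$i\in I_s$, and they are $\Gc_s$-measurable. By \eqref{ehat}, \eqref{samp},
\eqref{S} and \eqref{nu}, we have
$\min_V|\Lambda_s-\Lambda^V|\prec z_rn^{-1-c}$.

Given $\Gc_s$, the terms of $\Lambda^V$ are independent and centred under $P$,
by (E1) and \eqref{zero}. We may restrict to the $\Gc_s$-measurable event on
which
\[
\max_i|\hat e_i|\le\eps n^c,\qquad\|\mu_s-\mu_s^M\|\le\eps,\qquad
\#I_s+\#I_{s_-}\le4RM .
\]
There the terms are bounded by $C\eps n^c$, and their total variance is at most
$C(\eps n^c)^2z_r$. Bernstein's inequality in Hilbert space \cite{Pin} gives
\[
P\big(|\Lambda^V|>\eps n^{5c}z_r^{1/2}\,\big|\,\Gc_s\big)\le2\exp(-n^{8c}/C).
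\]
This survives the union bound over $\mathcal V$. Since
$\eps n^{5c}z_r^{-1/2}\le n^{-3/2+6c}\le n^{-1-c}$, we obtain \eqref{bias}.

By \eqref{m}, the total drift in $Y_t$ is therefore $\prec n^{-1-c}$. For the
martingale part, use \eqref{qv}, \eqref{S} and
$\int_0^h(1+\log(z_r/n))\,dr\le2h$. We conclude that
\begin{equation}\label{Y}
Y_t\prec\sqrt{h\eps}\le Cn^{-1+c/2},\qquad
\E^Q[|Y_t|^2;\,t<\tau]\le Cn^{-1}F(t)^{1/2}.
\end{equation}

\smallskip\noindent\textbf{Step 5: the entropy bound.}
The backbone is critical and $\chi_i$ is bounded. So \eqref{de} and It\^o's
formula give $\E^Q\Ec_{t\wedge\tau}\le C\int_0^tF$. With \eqref{D} and
\eqref{Y},
\[
F(t)\le Cn^{-2}+Cn^{-1}F(t)^{1/2}+C\int_0^tF(s)\,ds .
\]
Young's inequality and Gronwall's lemma yield
\begin{equation}\label{F}
F(T)+\E^Q\Ec_{T\wedge\tau}\le Cn^{-2}.
\end{equation}

For each backbone pair, the events whose rates differ under $P$ and $Q$ have
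total rate at most $Cn$. The ratios of these rates are $1+O(|\eta_i|)$, and are
bounded away from $0$ and $\infty$. Girsanov's formula gives
\[
\E^Q\log Z_{T\wedge\tau}\le
C\,\E^Q\int_0^{T\wedge\tau}\sum_{i\in\sB_t}\big(n\eta_i^2+|\chi_i|^2\big)\,dt .
\]
Before $\tau$, $\sum_{\sB_t}n\eta_i^2\le Cn^2\Delta_t^2$, which \eqref{F}
controls. For $\chi_i$, use \eqref{bbar}, and replace $x_i(s),\mu_s$ by
$y_i(s),\nu_s$ at a cost $O_\prec(\eps)$. For $t-s\le3h$, criticality gives
$\E^Q\sum_{\sB_t}|y_i(t)-y_i(s)|^2\le Cnh$, and \eqref{osc} gives
$Rn\,\E^Q\|\nu_t-\nu_s\|^2\le Cnh$. Since $nh=1/\kappa$,
\begin{equation}\label{ent}
\E^Q\log Z_{T\wedge\tau}\le C_R,\qquad\text{hence}\qquad
Q(Z_{T\wedge\tau}>K)\le\frac{C_R+1}{\log K}\quad\text{for }K>1 .
\end{equation}

\subsection{Passage to the limit}

We first bound the $Q$-probability that each condition in \eqref{stop} fails at
$\tau\le T$.
\begin{itemize}
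\item The processes $|\nu_t|$ and $\#\sB_t/n$ are martingales, and
$|\mu_t|\le|\nu_t|+CD_t$. The first two conditions thus fail with probability at
most $C/R$, where $C$ does not depend on $R$.
\item We have $Q(Z_{T\wedge\tau}<1/n)\le1/n$. The upper bound on $Z$ is handled
by \eqref{ent}, and the bound on $\Ec$ by \eqref{F}.
\item By \eqref{D} and \eqref{Y}, $D_t\prec n^{-1+c/2}$. Apply this on a grid of
mesh $n^{-3}$. Between grid points use \eqref{osc}, for $\nu$ under $Q$ and for
$\mu$ under $P$, recalling that $Z_{T\wedge\tau}\le Cn$. The bound on $D$ thus
fails with probability tending to $0$.
\item By Lemma \ref{L:lev}, the expected contribution of each population to
$\int_0^T\err$, under its own probability, is $M$ times the quantity in
\eqref{approx}. It vanishes for $\nu$ in case (b). Since $Z_{T\wedge\tau}\le Cn$,
the last condition fails with probability tending to $0$ as $N\to\infty$.
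\end{itemize}
Consequently,
\begin{equation}\label{contig}
\limsup_n\limsup_NQ(\tau\le T\text{ or }Z_T>K)\le\frac CR+\frac{C_R+1}{\log K}.
\end{equation}

Next we show that, for bounded Lipschitz $f(t,x,a)$,
\begin{equation}\label{close}
\la f,\Gamma^\mu\ra-\la f,\Gamma^\nu\ra\longrightarrow0
\quad\text{in $Q$-probability, in the same iterated limit.}
\end{equation}
As $R$ is arbitrary, we may work on $\{\tau>T\}$. In case (a), the claim follows
from $\sup_tD_t\le\eps$ and the tightness of $\nu$.

In case (b), we have $\Gamma^\nu=dt\,N^{-1}\sum_i\delta_{y_i}\otimes q_i$. Let
$s\in[t_{j-2},t_{j-1})$ and $t\in[t_j,t_{j+1})$. Write
$f_i(s)=f(s,x_i(s),a_i(s))$ and $f_i'(t)=\int f(t,y_i(t),a)\,q_i(da)$. Sampling
under $P$, criticality of the backbone, and sampling under $Q$ by (E2) give,
respectively,
\[
\frac1N\sum_{\mu_s}f_i(s)\approx\frac1n\sum_{\sB_s}f_i(s)
\approx\frac1n\sum_{\sB_t}f_i(s),\qquad
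\frac1n\sum_{\sB_t}f_i'(t)\approx\frac1N\sum_{\nu_t}f_i'(t).
\]
The errors are $O(n^{-1/3})$ in $L^1(Q)$ on $\{\tau>T\}$. By the choice of the
labels and Step 1, the average of $f_i(s)$ over $s\in[t_{j-2},t_{j-1})$ is
$f_i'(t)+O_\prec(n^{-1/2})$ for $i\in\sB_t$. Integrating in $t$ gives
\eqref{close}.

Let $\sQ_n$ be a limit point, as $N\to\infty$, of the laws of
$(\nu,\Gamma^\nu)$ under $Q$. In case (a), $\sQ_n=\sQ$. In case (b), (E2) shows
that on each interval $[t_j,t_{j+1}]$ the labelled population is a branching
particle system with exact coefficients. So $\sQ_n$ is stepwise labelled, and we
let $\sQ$ be a limit point of $(\sQ_n)$.

Let $G$ be a $[0,1]$-valued Lipschitz function of finitely many variables
$\la f,\Gamma\ra$. Under $P$, the law of $\Gamma^\mu$ converges to its law under
$\sP$. By \eqref{contig} and \eqref{close},
\[
\E^\sQ G\le K\,\E^\sP G+\frac CR+\frac{C_R+1}{\log K}.
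\]
By density in $L^1(\sP+\sQ)$, this extends to all Borel $G$ with values in
$[0,1]$. Take for $G$ the indicator of a $\sP$-null set. Letting $K\to\infty$
and then $R\to\infty$ gives $\sQ\ll\sP$. \qed

\end{document}
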